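\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\bG{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\cA{\mathcal{A}}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\Stab{\operatorname{Stab}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Super-strong approximation in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated linear group over a global function field, with semisimple Zariski closure, gives a family of expanders on reduction modulo all square-free ideals. This was open even for prime ideals. The proof rests on a criterion for expansion in products of finite simple groups of Lie type of bounded rank which involves only return probabilities. In particular, every connected Cayley graph of logarithmic girth of such a simple group is an expander, as Bourgain and Gamburd showed for $\SL_2(\F_p)$.
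\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about expansion in the finite quotients of linear groups. We first fix the meaning of the term; background may be found in \cite{tao}.

\begin{definition}[Expanders]
Let $S$ be a finite symmetric multiset in a finite group $G$, and let $\mu$ be the law of a uniformly chosen element of $S$. The pair $(G,S)$ is an \emph{$\eps$-expander} if every eigenvalue of convolution by $\mu$ on the functions of mean zero is at most $1-\eps$.
\end{definition}

When $|S|$ is bounded this is equivalent, up to a change in $\eps$, to asking that every unit vector in every nontrivial irreducible unitary representation be moved a distance at least $\eps$ by some element of $S$. It is therefore harmless to add the identity to $S$.

The method of Bourgain and Gamburd \cite{bg} proves expansion once the random walk is known to leave every proper subgroup at an exponential rate. It is often much easier to check that the walk leaves the \emph{trivial} subgroup. We give this weaker property a name.

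\begin{definition}[Diffuse sets]
Let $G=\prod_{i\in I}G_i$ be a product of finite simple groups, and for $J\subseteq I$ let $\pi_J$ be the projection onto $G_J=\prod_{j\in J}G_j$. Let $0<\tau\leq1$. We call $S$ \emph{$\tau$-diffuse} if for every nonempty $J\subseteq I$ there is an integer $0\leq n\leq\tau^{-1}\log|G_J|$ such that
\[ \mu^{2n}(\ker\pi_J)\leq |G_J|^{-\tau}. \]
\end{definition}

Here $\mu^n$ is the $n$-fold convolution. The left-hand side is the squared $\ell^2$-norm of the image of $\mu^n$ in $G_J$, so it is non-increasing in $n$. Our aim is to show that, in bounded rank, diffuse generating sets are already expanders.
\vspace{11pt}

\noindent\textsc{Notation.} The rank of a group of Lie type is that of the ambient algebraic group. A \emph{$K$-approximate subgroup} is a finite symmetric set $A\ni1$ such that $A^2$ is covered by $K$ left translates of $A$; it satisfies $|A^m|\leq K^{m-1}|A|$. For a unitary representation $\sigma$ and a measure $\nu$ we put $\sigma(\nu)=\sum_g\nu(g)\sigma(g)$. In a product as above we write $g_J=\pi_J(g)$, and we call $w(J)=\log|G_J|$ the \emph{weight} of $J$. The residue field at a place $v$ is $\F_v$.

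\section{Statement of results}

Using Helfgott's product theorem \cite{helfgott}, Bourgain and Gamburd \cite{bg} proved the following.

\begin{theorem}[Bourgain--Gamburd]\label{thm-bg}
Cayley graphs of $\SL_2(\F_p)$ of fixed degree and girth at least $\tau\log p$, with $\tau>0$ fixed and $p$ large, form a family of expanders.
\end{theorem}

It follows that a Zariski-dense subgroup of $\SL_2(\mathbb{Z})$ gives expanders modulo primes, a phenomenon now called \emph{super-strong approximation}. The product theorem was extended to all bounded ranks by Breuillard, Green and Tao \cite{bgt-announce,bgt} and by Pyber and Szab\'o \cite{ps}. After work of Bourgain, Gamburd and Sarnak \cite{bgs} and of Varj\'u \cite{varju} on square-free moduli, this led to the following result \cite{sgv}.

\begin{theorem}[Salehi Golsefidy--Varj\'u]\label{thm-sgv}
A finitely generated subgroup of $\GL_N(\mathbb{Q})$ gives a family of expanders modulo the square-free integers prime to its denominators if and only if the identity component of its Zariski closure is perfect.
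\end{theorem}

Two further difficulties arise in positive characteristic. The residue fields may have large subfields, and many of them may be isomorphic. Thus the walk might concentrate on a subfield subgroup or on a twisted diagonal. Following work of Bradford \cite{bradford} on $\SL_2$, Longo and Salehi Golsefidy \cite{lsg} obtained expansion for moduli chosen to avoid both difficulties.

\begin{theorem}[Longo--Salehi Golsefidy]
Let $p>5$ and let $\Gamma\leq\GL_N(\F_p(t))$ be finitely generated. Suppose that its Zariski closure is connected, simply connected and absolutely almost simple, and that its adjoint trace field is $\F_p(t)$. Then there is $c_0$ such that $\Gamma$ gives expanders modulo those square-free polynomials whose irreducible factors have distinct degrees, none of which has a prime factor below $c_0$.
\end{theorem}

Recently Becker and Breuillard \cite[\S1, Remark (g)]{bb} recorded the extension of Theorem \ref{thm-sgv} to positive characteristic as an open problem. They note that their method reaches prime ideals of prime degree, or most prime ideals, but not all prime ideals. Our main result solves the problem for semisimple groups.

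\begin{theorem}\label{main}
Let $k$ be a global field and let $S\subseteq\GL_N(k)$ be a finite symmetric set. Suppose that the Zariski closure of $\Gamma=\langle S\rangle$ has semisimple identity component. Then there is $\eps>0$ with the following property. If $V$ is any finite set of non-archimedean places at which $S$ is integral, and
\[ \pi_V:\Gamma\to\prod_{v\in V}\GL_N(\F_v) \]
is the reduction map, then $(\pi_V(\Gamma),\pi_V(S))$ is an $\eps$-expander.
\end{theorem}

There is no condition on the characteristic, on the trace field, or on the degrees of the places. We deduce the theorem from a statement about finite groups.

\begin{theorem}\label{criterion}
Let $G$ be a direct product of any number of finite simple groups of Lie type of rank at most $r$. Let $S\ni1$ be a symmetric multiset of size at most $d$ which generates $G$ and is $\tau$-diffuse. Then $(G,S)$ is an $\eps$-expander, where $\eps>0$ depends only on $r$, $d$ and $\tau$.
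\end{theorem}

The case of one factor extends Theorem \ref{thm-bg} to all bounded ranks and all finite fields.

\begin{theorem}\label{girth}
Let $G$ be a finite simple group of Lie type of rank at most $r$. Every connected Cayley graph of $G$ of degree at most $d$ and girth at least $\tau\log|G|$ is an $\eps$-expander, where $\eps=\eps(r,d,\tau)>0$.
\end{theorem}

As far as we know, this is new already for $\PSL_3(\F_p)$ and $\PSL_2(\F_{2^f})$. Earlier work in higher rank controls the proper subgroups by means of extra information about the generators, such as products of random matrices, ping-pong \cite{sgv}, strongly dense free subgroups \cite{bggt} or heights \cite{bb}. Here we use only the fact that $S$ generates.

\section{The case of one simple factor}\label{one}

We first prove Theorem \ref{criterion} for simple $G$, where the main idea is easiest to see. Let us begin with the known facts that we need. There are $\gamma,\beta>0$, depending only on $r$, such that the following hold in every finite simple group $G$ of Lie type of rank at most $r$.

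\begin{enumerate}
\item[(P)] If $A$ generates $G$, then $A^3=G$ or $|A^3|\geq|A|^{1+\gamma}$ \cite{bgt,ps}.
\item[(Q)] Every nontrivial irreducible character $\chi$ has $\chi(1)\geq|G|^\beta$ \cite{ls}. Consequently, any three subsets of size greater than $|G|^{1-\beta/3}$ have product $G$ \cite{gowers}.
\item[(C)] For such $\chi$ and all $g\neq1$ we have $|\chi(g)|\leq|G|^{-\beta}\chi(1)$ \cite{gluck}.
\end{enumerate}

The next two lemmas are the Bourgain--Gamburd argument, in the form that we shall use.

\begin{lemma}\label{machine}
Let $\delta>0$, let $G$ be any finite group which is sufficiently large in terms of $\delta$ and $\beta$, and let $\nu$ be a symmetric probability measure on $G$. Suppose that $\nu(zA)\leq|G|^{-\delta}$ for every $z\in G$ and every $|G|^\delta$-approximate subgroup $A$ with $|A|\leq|G|^{1-\beta/4}$. Then $\|\sigma(\nu)\|\leq|G|^{-c}$ for every irreducible $\sigma$ of dimension at least $|G|^\beta$, where $c=c(\delta,\beta)>0$.
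\end{lemma}

\begin{proof}
The weighted Balog--Szemer\'edi--Gowers lemma \cite[\S1.4]{tao} states the following, with $C$ absolute. If $K\geq2$ and $\|\nu*\nu\|_2\geq\|\nu\|_2/K$, then there are a $K^C$-approximate subgroup $A$ and an element $z$ with $|A|\leq K^C\|\nu\|_2^{-2}$ and $\nu(zA)\geq K^{-C}$.

Take $K=|G|^{\delta'}$, where $0<C\delta'<\min(\delta,\beta/4)$. Our hypothesis passes to the convolution powers of $\nu$. Hence each convolution square divides the $\ell^2$-norm by at least $K$, until the squared norm is at most $|G|^{-1+\beta/2}$. This happens for some $\nu^m$ with $m$ bounded. Plancherel's formula then gives
$(\dim\sigma)\|\sigma(\nu)\|^{2m}\leq|G|\|\nu^m\|_2^2\leq|G|^{\beta/2}$.
\end{proof}

\begin{lemma}\label{simple-machine}
Let $\kappa>0$, and let $G$ be a simple group of Lie type of rank at most $r$, sufficiently large in terms of $r$ and $\kappa$. Suppose that the symmetric probability measure $\nu$ gives mass at most $2|G|^{-\kappa}$ to every coset of a proper subgroup. Then $\|\sigma(\nu)\|\leq|G|^{-c}$ for every nontrivial irreducible $\sigma$, where $c=c(r,\kappa)>0$.
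\end{lemma}

\begin{proof}
Let $A$ be as in Lemma \ref{machine}, with $\delta$ small. Then $|A^3|\leq|G|^{2\delta}|A|<|G|$. By (P), either $A$ lies in a proper subgroup or $|A|\leq|G|^{2\delta/\gamma}$. In both cases $\nu(zA)\leq2|G|^{2\delta/\gamma-\kappa}\leq|G|^{-\delta}$. Now apply Lemma \ref{machine} and (Q).
\end{proof}

It remains to deal with the proper subgroups. Given a linear representation $\rho$ of $G$, call a subgroup $H$ \emph{degenerate} if the linear span of $\rho(H)$ is strictly smaller than that of $\rho(G)$. The following is proved in \S\ref{lp-sec}.

\begin{lemma}\label{lp}
Every finite simple group $G$ of Lie type of rank at most $r$ has a faithful representation $\rho$, over some field and of dimension at most $m=m(r)$, such that $H\cap gHg^{-1}$ is degenerate whenever $H$ is a maximal subgroup and $g\in G\setminus H$.
\end{lemma}

We fix such a $\rho$ for each simple group. Subgroups and conjugates of degenerate subgroups are degenerate. So is the centraliser of any $g\neq1$, since $\rho(g)$ commutes with its span but not with all of $\rho(G)$.

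With the next section in mind, let $G=\prod_iG_i$ be as in Theorem \ref{criterion}. We say that a $G$-set $\Omega$ is \emph{thin at $j$} if it is transitive, has at least two points, and the pointwise stabiliser of any two distinct points has degenerate image in $G_j$. By Lemma \ref{lp}, the set $G_j/H$ is thin at $j$ for every maximal subgroup $H$ of $G_j$. The heart of the paper is the following statement.

\begin{lemma}[Random tuples have trivial stabiliser]\label{key}
There is $t=t(r)$ with the following property. Let $S$ generate $G$, let $\Omega$ be thin at $j$, and let $\nu$ be a probability measure on $\Omega$ such that
\[ |\nu(sE)-\nu(E)|\leq\frac1{2t}\qquad(s\in S,\ E\subseteq\Omega). \]
Then, with probability at least $9/10$, the pointwise stabiliser of $t$ independent samples from $\nu$ has trivial image in $G_j$.
\end{lemma}

\begin{proof}
Put $t=2^{20m^2}$, and regard the representation $\rho$ of $G_j$ as a representation of $G$. For a tuple $x$ of points of $\Omega$, let $\cA(x)$ be the linear span of $\rho(\Stab x)$. This is an algebra of dimension at most $m^2$. It can only shrink when the tuple is extended, and
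\[ \cA(gx)=\rho(g)\cA(x)\rho(g)^{-1}. \]

Let $e_l$ be the expected dimension of $\cA(x)$ when $x$ consists of $2^l$ independent samples. The sequence $e_l$ is non-increasing, so $e_l-e_{l+1}\leq1/20$ for some $1\leq l\leq20m^2$. Let $x,y$ be independent random tuples of this length $2^l$. Each of $\cA(x)$ and $\cA(y)$ equals $\cA(x,y)$ with probability at least $19/20$. Hence $\cA(x)=\cA(y)$ with probability at least $9/10$. By independence, there is a fixed algebra $\cA$ with
\begin{equation}\label{popular}
\PP(\cA(x)=\cA)\geq9/10.
\end{equation}

For $s\in S$, the laws of $x$ and $sx$ are at total variation distance at most $2^l/(2t)\leq1/2$. Thus $\cA(x)$ equals $\rho(s)\cA\rho(s)^{-1}$ with probability at least $4/10$. By \eqref{popular}, this forces $\rho(s)\cA\rho(s)^{-1}=\cA$. Since $S$ generates $G$, the subgroup
\[ R=\{g\in G_j:\rho(g)\in\cA\} \]
is normal in $G_j$.

Every point of $\Omega$ is moved by some $s\in S$, so it has mass at most $\frac12(1+\frac1{2t})\leq\frac34$. The first two entries of $x$ are therefore distinct with probability at least $1/4$. This event meets the one in \eqref{popular}, so thinness shows that $\cA$ is spanned by a degenerate subgroup. Hence $R\neq G_j$, and so $R=1$.

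On the event in \eqref{popular}, the image of $\Stab x$ in $G_j$ lies in $R$ and is therefore trivial. It stays trivial when $x$ is extended to length $t$.
\end{proof}

\emph{Remark.} This resembles the conjugation invariance lemma of Breuillard, Green and Tao \cite[\S3]{bgt-announce}. There, a gap between the tori which are involved with a set and those which are not turns approximate invariance into exact invariance under the generators, and so under the whole group. Here \eqref{popular} supplies the gap. The use of an invariant measure to produce a normal subgroup also recalls Furstenberg's proof of the Borel density theorem \cite{furstenberg}.
\vspace{11pt}

To apply the lemma we need the standard relation between isoperimetry and random walks. Call a nonempty subset $X$ of a $G$-set \emph{$\eps$-invariant} if $|sX\setminus X|\leq\eps|X|$ for all $s\in S$.

\begin{lemma}\label{iso}
Let $S\ni1$ be symmetric of size at most $d$, let $\Omega$ be a finite $G$-set, and let $0<\eps\leq1/2$.
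\begin{enumerate}
\item[(i)] If $Y\subseteq\Omega$ is $\eps$-invariant, then for each $n$ there is $y\in Y$ with $\mu^{2n}(\Stab y)\geq e^{-4\eps n}/|Y|$.
\item[(ii)] If $\Omega$ has no $\eps$-invariant subset of size at most $M$, then for all $x,y\in\Omega$ and all $n$,
\[ \mu^n\{g:gx=y\}\leq(e^{-cn}+2/M)^{1/2},\qquad c=\eps^2/(4d^4). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the self-adjoint operator on $\ell^2(\Omega)$ defined by $\mu$.

(i) We have $\langle P1_Y,1_Y\rangle\geq(1-\eps)|Y|$. The spectral theorem and Jensen's inequality give $\|P^n1_Y\|_2^2\geq(1-\eps)^{2n}|Y|$. By the triangle inequality, some $y\in Y$ has $\mu^{2n}(\Stab y)=\|P^n\delta_y\|_2^2\geq(1-\eps)^{2n}/|Y|$.

(ii) Let $f$ be a probability density on $\Omega$, and put $h=\max(f-1/M,0)$. The support of $h$ has size at most $M$, and $\|h\|_2^2\geq\|f\|_2^2-2/M$. Applying the hypothesis to the level sets of $h^2$, we get
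\[ \eps\|h\|_2^2\leq\sum_{s\in S}\|s(h^2)-h^2\|_1\leq2\|h\|_2\sum_{s\in S}\|sh-h\|_2. \]
So some $s$ has $\|sf-f\|_2\geq\|sh-h\|_2\geq\eps\|h\|_2/(2d)$. As $1\in S$, it follows that
\[ \|f\|_2^2-\|Pf\|_2^2=\tfrac12\,\mathbb{E}_{s,s'\in S}\|sf-s'f\|_2^2\geq c\,(\|f\|_2^2-2/M). \]
Iterating from $f=\delta_x$ gives $\|P^n\delta_x\|_2^2\leq e^{-cn}+2/M$.
\end{proof}

We can now prove Theorem \ref{criterion} for simple $G$. Let $H$ be a maximal subgroup and put $\eps=\tau^2/(64t)$. Suppose that $X\subseteq G/H$ is $\eps$-invariant and that $|X|\leq|G|^{\tau/(4t)}$. Let $Y$ be the set of tuples in the Cartesian power $X^t$ which have trivial stabiliser. Lemma \ref{key} gives $|Y|\geq|X|^t/2$. Having trivial stabiliser is a $G$-invariant condition, so $Y$ is $2t\eps$-invariant. With $n=\lfloor\tau^{-1}\log|G|\rfloor$, Lemma \ref{iso}(i) gives
\[ \mu^{2n}(1)\geq|G|^{-\tau/8}|G|^{-\tau/4}, \]
which is impossible because $S$ is $\tau$-diffuse.

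So there is no such $X$. By Lemma \ref{iso}(ii), $\mu^n(gH)\leq2|G|^{-\tau/(8t)}$ for some $n=O_{r,d,\tau}(\log|G|)$ independent of $g$ and $H$. If $G$ is large, Lemma \ref{simple-machine} applied to $\mu^n$ yields $\|\sigma(\mu)\|^n\leq|G|^{-c}$ for every nontrivial irreducible $\sigma$, which is the required gap. Only finitely many pairs $(G,S)$ remain, and each has a positive gap.\qed
\vspace{11pt}

Theorem \ref{girth} follows. The graph has degree at least $3$, since $G$ is neither cyclic nor dihedral. Add the identity to the generating set. While $2n$ is less than the girth, $\mu^{2n}(1)$ is the return probability of a lazy walk on a regular tree, which is at most $e^{-cn}$ with $c=c(d)>0$ \cite{kesten}. So for large $G$ the generating set is $\tau'$-diffuse, with $\tau'=\tau'(d,\tau)>0$.

\section{Sets that generate a product}

Throughout this section $G=\prod_{i\in I}G_i$ and $S$ are as in Theorem \ref{criterion}, and constants may depend on $r$, $d$ and $\tau$. The argument just given extends to a product of thin sets.

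\begin{proposition}\label{nonconc}
There are $\kappa,L>0$ with the following property. Let $J\subseteq I$. For each $j\in J$, let $\Omega_j$ be thin at $j$ and let $x_j,y_j\in\Omega_j$. Then for all $n\geq Lw(J)$,
\[ \mu^n\{g:gx_j=y_j\text{ for all }j\in J\}\leq2e^{-\kappa w(J)}. \]
\end{proposition}

\begin{proof}
We may assume that $J$ is nonempty. Put $\eps=\tau^2/(64t)$. By Lemma \ref{iso}(ii), it suffices to show that $\prod_{j\in J}\Omega_j$ has no $\eps$-invariant subset $X$ with $|X|\leq e^{\tau w(J)/(4t)}$.

Suppose that $X$ is such a set. For a $t$-tuple $x$ of points of $\prod_j\Omega_j$, let $J(x)$ be the set of $j\in J$ for which $\Stab x$ has trivial image in $G_j$. Note that $J(gx)=J(x)$. Lemma \ref{key} applies to each marginal of the uniform measure on $X$, so each $j\in J$ lies in $J(x)$ for at least nine tenths of the $x\in X^t$. By Markov's inequality, the set
\[ Y=\{x\in X^t:w(J(x))\geq w(J)/2\} \]
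contains at least half of $X^t$. It is therefore $2t\eps$-invariant.

Let $n=\lfloor w(J)/\tau\rfloor$. Lemma \ref{iso}(i) provides $y\in Y$ with
\[ e^{-3\tau w(J)/8}\leq\mu^{2n}(\Stab y)\leq\mu^{2n}(\ker\pi_{J(y)})\leq e^{-\tau w(J)/2}, \]
a contradiction.
\end{proof}

We next need a substitute for (P). Varj\'u's product theorem \cite{varju} allows only boundedly many isomorphic factors, so we argue directly. The regular tree in Step 2 comes from \cite{bgs,varju}, and the use of approximate homomorphisms in Step 4 follows \cite{varju}.

\begin{proposition}\label{approx}
For every $\eta>0$ there is $\delta>0$ such that the following holds. If $|G|\geq1/\delta$, $n\geq L\log|G|$, and $A$ is a $|G|^\delta$-approximate subgroup with $|A|\leq|G|^{1-\eta}$, then $\mu^n(zA)\leq|G|^{-\delta}$ for all $z\in G$.
\end{proposition}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $\delta\to0$ and with $r,d,\tau,\eta$ fixed. Put $W=\log|G|$, which tends to infinity. Asymptotic notation refers to this sequence. For each fixed $C$,
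\begin{equation}\label{flat}
\log|A^C|=\log|A|+o(W).
\end{equation}
Since $S$ generates $G$, the projections to the $G_i$ have distinct kernels in a free group of rank $d$. So for each $M$ there are only $O_{M,d}(1)$ factors of order at most $M$. It follows that
\begin{equation}\label{few}
|I|=o(W),\qquad\sum_{i\in I}\log(1+\log|G_i|)=o(W).
\end{equation}

Let $a$ be the random element of $A$ with $\PP(a=g)=\mu^n(zg)/\mu^n(zA)$. Call a subset of $G$ \emph{basic at $j$} if it has the form $\{g:gx=y\}$, where $x,y$ are points of a $G$-set which is thin at $j$. The preimage of any coset of a proper subgroup of $G_j$ is contained in such a set. If $E_j$ is basic at $j$ for each $j\in J$, then Proposition \ref{nonconc} gives
\begin{equation}\label{basic}
\PP\Big(a\in\bigcap_{j\in J}E_j\Big)\leq2e^{\delta W-\kappa w(J)}.
\end{equation}

\emph{Step 1: most coordinates of $a$ are well spread.} We claim the following.
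\begin{itemize}
\item[$(*)$] Suppose that, for each $j\in J$, the set $E_j$ is a union of at most $|G_j|^{\kappa/2}$ sets basic at $j$, and that $\PP(a\in E_j)\geq1/2$. Then $w(J)=o(W)$.
\end{itemize}
Indeed, the set $\{j\in J:a\in E_j\}$ has weight at least $w(J)/4$ with probability at least $1/3$. Apply \eqref{basic} to each possible value of this set and to each choice of basic sets. We obtain
\[ 1/3\leq2^{|I|+1}e^{\delta W-\kappa w(J)/8}, \]
and $(*)$ follows from \eqref{few}.

For each $i$, start with the law of $a_i$ and repeatedly delete any coset of a proper subgroup whose remaining mass exceeds $|G_i|^{-\kappa/2}$. At most $|G_i|^{\kappa/2}$ cosets are deleted. By $(*)$, at least half of the mass survives for all $i$ outside a set of weight $o(W)$. For these $i$, the law of $a_i$ dominates $\nu_i/2$, where $\nu_i$ is a probability measure giving mass at most $2|G_i|^{-\kappa/2}$ to every coset of a proper subgroup.

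Let $b=a^{-1}a'\in A^2$, where $a'$ is an independent copy of $a$. Let $\lambda_i$ be the law of $u^{-1}u'$, where $u,u'$ are independent with law $\nu_i$. Then $\lambda_i$ is symmetric and obeys the same bound on cosets. We discard the factors of bounded order and apply Lemma \ref{simple-machine}. There is thus a constant $c>0$ such that, for all $i$ outside a set of weight $o(W)$,
\begin{equation}\label{good}
\text{the law of $b_i$ dominates $\lambda_i/4$},\quad\text{and}\quad\|\sigma(\lambda_i)\|\leq|G_i|^{-c}
\end{equation}
for every nontrivial irreducible representation $\sigma$ of $G_i$.

\emph{Step 2: a regular tree.} Order $I$, and view $A$ as the set of leaves of its tree of initial segments. There is a subset $B\subseteq A$ in whose tree each node of depth $i-1$ has exactly $D_i$ children, and such that
\begin{equation}\label{tree}
\log|B|=\sum_i\log D_i=\log|A|-o(W).
\end{equation}
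To see this, prune from the last level to the first. At level $i$, let $n_D$ count the nodes of depth $i-1$ with at least $D$ children, and choose $D=D_i$ to maximise $Dn_D$. Keep only those nodes, with exactly $D_i$ children each. We have $\sum_Dn_D\leq(1+\log|G_i|)D_in_{D_i}$, and the subtrees below this level already have equal size. So the number of leaves falls by a factor of at most $1+\log|G_i|$. Now \eqref{few} gives \eqref{tree}.

\emph{Step 3: the branching is nearly full or very small.} Fix
\[ \theta=\min(\beta/3,\ \kappa\eta/400). \]
Call $i$ \emph{intermediate} if $|G_i|^\theta\leq D_i\leq|G_i|^{1-\theta}$. We claim that the intermediate indices have total weight $o(W)$.

Let $X,X'$ be uniform on $B$, with $X,X',b$ independent, and put $Z=XbX'\in A^4$. Write $\mathrm{H}$ for Shannon entropy. By the chain rule,
\begin{equation}\label{chain}
\log|A^4|\geq\mathrm{H}(Z\mid b)\geq\sum_i\mathrm{H}(Z_i\mid X_{<i},X'_{<i},b).
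\end{equation}
Given $X_{<i}$ and $X'_{<i}$, the variables $X_i,X_i'$ are independent and uniform on sets $U,U'\subseteq G_i$ of size $D_i$. The entropy of $X_ihX_i'$ is then at least $\log D_i$ for every $h\in G_i$.

Suppose now that $i$ is intermediate and satisfies \eqref{good}. Let $f$ be the law of $u_1^{-1}u_2$ for independent uniform $u_1,u_2\in U$. Let $f'$ be the law of $u_1'u_2'^{-1}$ for independent uniform $u_1',u_2'\in U'$. Two independent copies of $X_ihX_i'$ coincide with probability
\[ Q(h)=\sum_{g\in G_i}f(hgh^{-1})f'(g). \]
First average over uniform $h\in G_i$. The term $g=1$ contributes $D_i^{-2}$. For $g\neq1$, let $m_g$ be the uniform measure on the conjugacy class of $g$. The eigenvalues of convolution by $m_g$ are character ratios, so (C) gives
\[ \mathbb{E}_hf(hgh^{-1})=D_i^{-2}\langle1_U*m_g,1_U\rangle\leq|G_i|^{-1}+D_i^{-1}|G_i|^{-\beta}. \]
Next apply \eqref{good} to the conjugation representation on $\ell^2(G_i)$. It shows that averaging $Q$ against $\lambda_i$, in place of the uniform measure, changes the result by at most $|G_i|^{-c}\|f\|_2\|f'\|_2\leq D_i^{-1}|G_i|^{-c}$. Altogether
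\[ \mathbb{E}_{h\sim\lambda_i}Q(h)\leq4D_i^{-1}|G_i|^{-c'},\qquad c'=\min(\theta,\beta,c). \]

The entropy of $X_ihX_i'$ is at least $-\log Q(h)$. By Jensen's inequality and the first part of \eqref{good}, the $i$th term of \eqref{chain} is therefore at least
\[ \log D_i+\tfrac14(c'\log|G_i|-\log4). \]
Every other term is at least $\log D_i$. The claim now follows from \eqref{flat}, \eqref{few} and \eqref{tree}.

Put $I_1=\{i:D_i>|G_i|^{1-\theta}\}$. The claim and \eqref{tree} give
\begin{equation}\label{upper}
\log|A|\leq w(I_1)+\theta W+o(W).
\end{equation}
Also $\pi_{I_1}(B^3)=G_{I_1}$. Indeed, we may build three elements of $B$ one coordinate at a time, and at each $i\in I_1$ property (Q) lets us prescribe the product of their $i$th coordinates. In particular $w(I_1)\leq\log|A^3|$, and so
\begin{equation}\label{rest}
w(I\setminus I_1)\geq\eta W-o(W).
\end{equation}

\emph{Step 4: an element of the kernel with large support.} Choose a section $\psi:G_{I_1}\to A^3$ of $\pi_{I_1}$. Let $u,v$ be uniform in $G_{I_1}$, with $u,v,a$ independent. The random elements
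\[ g=\psi(u)\psi(v)\psi(uv)^{-1},\qquad g'=a\,\psi(u)\,\psi(a_{I_1}u)^{-1} \]
lie in $A^9\cap\ker\pi_{I_1}$. We use the homomorphism test \cite{blr,bclr}: if a map between finite groups is multiplicative on at least $99\%$ of pairs, then it agrees with a homomorphism on at least $98\%$ of its domain.

Let $j\notin I_1$, and suppose that $\PP(g_j\neq1)<1/100$. The test gives a homomorphism $\phi_j:G_{I_1}\to G_j$ which agrees with the $j$th coordinate of $\psi$ on at least $98\%$ of $G_{I_1}$. Both $u$ and $a_{I_1}u$ are uniform, so
\[ \PP(g_j'\neq1)\geq\PP\big(a_j\neq\phi_j(a_{I_1})\big)-1/25. \]
Let $G$ act on the set $G_j$ by
\[ h\cdot x=h_j\,x\,\phi_j(h_{I_1})^{-1}. \]
This action is transitive because $j\notin I_1$. If $h$ fixes distinct points $x$ and $y$, then $h_j$ centralises $xy^{-1}$. Hence the action is thin at $j$, and the set $\{h:h_j=\phi_j(h_{I_1})\}$, which is the stabiliser of $1$, is basic at $j$. By $(*)$, the $j$ for which $a$ lies in this set with probability at least $1/2$ have total weight $o(W)$.

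Thus $\PP(g_j\neq1)+\PP(g_j'\neq1)\geq1/100$ for all $j\notin I_1$ outside a set of weight $o(W)$. By \eqref{rest}, some value $h$ of $g$ or $g'$ has support $J=\{j:h_j\neq1\}$ of weight at least $\eta W/200-o(W)$.

\emph{Step 5: conclusion.} The conjugate $aha^{-1}$ lies in $A^{11}\cap\ker\pi_{I_1}$. Prescribing its value confines $a_j$ to a coset of the centraliser of $h_j$, for each $j\in J$. By \eqref{basic}, it therefore takes at least $e^{\kappa\eta W/200-o(W)}$ values. Multiplying these by the values of $\psi$ gives
\[ \log|A^{14}|\geq w(I_1)+\kappa\eta W/200-o(W). \]
Since $\theta\leq\kappa\eta/400$, this contradicts \eqref{flat} and \eqref{upper}.
\end{proof}

To finish the proof of Theorem \ref{criterion}, let $\sigma$ be a nontrivial irreducible representation of $G$. The hypotheses pass to subproducts, so we may assume that $\sigma$ is nontrivial on every factor. Then $\dim\sigma\geq|G|^\beta$ by (Q). As before, we may also assume that $G$ is large. Put $n=\lceil L\log|G|\rceil$. Proposition \ref{approx}, with $\eta=\beta/4$, verifies the hypothesis of Lemma \ref{machine} for $\mu^n$. Hence $\|\sigma(\mu)\|\leq|G|^{-c/n}$, which is bounded away from $1$.\qed

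\section{A Larsen--Pink-type lemma}\label{lp-sec}

We now prove Lemma \ref{lp}. For each irreducible root system, fix an embedding of the adjoint Chevalley group scheme in a special linear group over $\mathbb{Z}$. Let $\bG$ be such a group, of rank at most $r$, over $\overline{\F}_p$. Write $\mathcal{P}_M$ for the space of functions on $\bG$ given by polynomials of degree at most $M$ in the matrix entries. A subgroup is \emph{$M$-dense} if no nonzero element of $\mathcal{P}_M$ vanishes on it.

\begin{theorem}[Larsen--Pink \cite{lp}]\label{thm-lp}
There is $M=M(r)\geq1$ such that every finite $M$-dense subgroup $H$ of $\bG$ satisfies
\[ [\bG^\Phi,\bG^\Phi]\leq H\leq\bG^\Phi \]
for some Steinberg endomorphism $\Phi$. The group $[\bG^\Phi,\bG^\Phi]$ is simple and has index $O_r(1)$ in $\bG^\Phi$.
\end{theorem}

Conversely, all but finitely many finite simple groups of Lie type of rank at most $r$ are $M$-dense in their ambient adjoint group $\bG$. This follows from the Schwartz--Zippel estimates of \cite[\S5]{bggt}; see also \cite[\S3]{bb}.

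For the finitely many exceptions, let $\rho$ be the regular representation, so that every proper subgroup is degenerate. Otherwise let $\rho$ be the action of $G$ on $\mathcal{P}_M$ by right translation, which is faithful and of bounded dimension. If a nonzero $f\in\mathcal{P}_M$ vanishes on a subgroup $H$, then the functional $T\mapsto(Tf)(1)$ vanishes on $\rho(H)$ but not on $\rho(G)$. So every subgroup which is not $M$-dense is degenerate.

Let $H$ be maximal in $G$ and let $g\in G\setminus H$. If $H$ is degenerate we are done. If not, then $H$ is $M$-dense and Theorem \ref{thm-lp} applies. We cannot have $G\leq\bG^\Phi$, as this would give $G=[G,G]\leq H$. By maximality, $H=G\cap\bG^\Phi$. Therefore $c=\Phi(g)g^{-1}$ is not the identity.

If $h\in H\cap gHg^{-1}$, then $\Phi$ fixes both $h$ and $g^{-1}hg$. So $\Phi(g)^{-1}h\Phi(g)=g^{-1}hg$, which says that $h$ commutes with $c$. The centre of $\bG$ is trivial, so some entry of $xc-cx$ is a nonzero linear function of $x\in\bG$. It vanishes on $H\cap gHg^{-1}$, which is therefore degenerate.\qed
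\vspace{11pt}

The observation that distinct conjugates of a subfield subgroup meet inside a proper algebraic subgroup is not new; compare \cite{lsg}. What we add is its use in Lemma \ref{key}.

\section{Proof of Theorem \ref{main}}

Let $\bH$ be the identity component of the Zariski closure of $\Gamma$. We may assume that it is nontrivial, since otherwise $\Gamma$ is finite. Replacing $k$ by a finite extension, and each place by one above it, does not change the groups $\pi_V(\Gamma)$. So we may assume that there is a central isogeny
\[ \phi=(\phi_1,\dots,\phi_s):\bH\to\bG_1\times\dots\times\bG_s \]
over $k$, where the $\bG_l$ are simple adjoint Chevalley groups. Let $e$ be the order of its kernel as a group scheme. The group $\Gamma_1=\Gamma\cap\bH$ has finite index in $\Gamma$, so it is finitely generated. It is Zariski-dense in $\bH$.

\emph{The finite quotients.} There is a finite set $\Sigma$ of places such that the following hold for all $v\notin\Sigma$.
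\begin{enumerate}
\item[(a)] The reductions $\phi_{l,v}:\Gamma_1\to\bG_l(\F_v)$ are defined and factor through $\pi_v(\Gamma_1)$. Their common kernel in $\pi_v(\Gamma_1)$ is central, of exponent dividing $e$.
\item[(b)] Each $\phi_{l,v}(\Gamma_1)$ is $M$-dense.
\end{enumerate}
Statement (a) follows by spreading out the isogeny. For (b), choose a basis $(f_i)$ of the functions of degree at most $M$ on $\bG_l$ over $k$. By density there are $\gamma_j\in\Gamma_1$ with $\det(f_i(\phi_l(\gamma_j)))\neq0$. For almost all $v$ this determinant is a unit and the reductions of the $f_i$ span $\mathcal{P}_M$.

By Theorem \ref{thm-lp}, each $\phi_{l,v}(\Gamma_1)$ has a normal subgroup $G_{l,v}$ of bounded index which is simple of Lie type and of bounded rank. A finitely generated group has only finitely many subgroups of a given index. So we can choose a normal subgroup $\Lambda$ of finite index in $\Gamma$, contained in $\Gamma_1$, such that $\phi_{l,v}(\Lambda)\leq G_{l,v}$ for all $l$ and all $v\notin\Sigma$. By normality, $\phi_{l,v}(\Lambda)$ is either trivial or equal to $G_{l,v}$. We may also require that $\pi_v(\Lambda)=1$ for each $v\in\Sigma$ at which $\pi_v$ is defined.

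Now fix $V$. The image of $\Lambda$ under the maps $\phi_{l,v}$, with $v\in V\setminus\Sigma$, is a subdirect product of nonabelian simple groups. It therefore projects isomorphically onto a subproduct $G=\prod_{i\in I}G_i$, where $I$ is a set of pairs $(l,v)$. By (a), $\pi_V(\Lambda)$ is an extension of $G$ by a central subgroup of exponent dividing $e$.

\emph{Diffuseness.} Fix a finite symmetric generating set $T\ni1$ of $\Lambda$, and let $\mu$ be uniform on $T$. All constants below are independent of $V$. Each $\phi_l(\Lambda)$ is finitely generated and Zariski-dense in $\bG_l$, so it contains a nonabelian free group by the Tits alternative \cite{tits}. Kesten's theorem \cite{kesten} then gives $c>0$ with
\begin{equation}\label{kesten}
\mu^{2n}(\ker\phi_l)\leq e^{-cn}\qquad\text{for all }n\text{ and }l.
\end{equation}

Let $J\subseteq I$ be nonempty. Since $\log|G_{l,v}|=O(\log|\F_v|)$, there is an $l$ for which the set $V'=\{v:(l,v)\in J\}$ satisfies $\sum_{v\in V'}\log|\F_v|\geq c_1w(J)$. Suppose that $\gamma\in T^{2n}$ has trivial image in $G_J$ but that $\phi_l(\gamma)\neq1$. A nonzero entry of $\phi_l(\gamma)-1$ has logarithmic height $O(n)$ and vanishes at every $v\in V'$. By the product formula, $w(J)=O(n)$.

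Hence, if $n=\lfloor c_2w(J)\rfloor$ with $c_2>0$ small, every element of $T^{2n}$ which is trivial in $G_J$ lies in $\ker\phi_l$. When $w(J)$ is large, \eqref{kesten} now gives the inequality required for diffuseness. When $w(J)$ is bounded we take $n=1$ instead, for which the return probability is at most $1-|T|^{-2}$. So the image of $T$ in $G$ is $\tau$-diffuse, with $\tau>0$ independent of $V$. By Theorem \ref{criterion}, the pairs $(G,T)$ form a family of expanders.

\emph{The centre.} Let $\sigma$ be a nontrivial irreducible representation of $\pi_V(\Lambda)$, and let $\xi$ be a unit vector which each element of $T$ moves by at most $\alpha$. We show that $\alpha$ is bounded below.

If $\dim\sigma=1$, then $\sigma$ takes values in the $e$th roots of unity, because $G$ is perfect. The bound is then clear. If $\dim\sigma\geq2$, let $P_\xi$ be the orthogonal projection onto $\mathbb{C}\xi$. The traceless operator $P_\xi-(\dim\sigma)^{-1}\mathrm{Id}$ has Hilbert--Schmidt norm at least $1/\sqrt2$, and conjugation by an element of $T$ moves it by at most $2\alpha$. By Schur's lemma, the traceless operators form a representation of $G$ with no nonzero invariant vector. The bound follows from the expansion of $(G,T)$.

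\emph{Finite index.} Finally, let $\sigma$ be a nontrivial irreducible representation of $\pi_V(\Gamma)$. If it is trivial on $\Lambda$, it is one of finitely many representations of $\Gamma/\Lambda$. If not, it has no nonzero $\Lambda$-invariant vector, since $\Lambda$ is normal. In that case we have just seen that every unit vector is moved a definite distance by some element of $T$. The elements of $T$ are words of bounded length in $S$, so the same holds for $S$.\qed

\section{Applications and further remarks}

Expanders of bounded degree have logarithmic diameter. The most concrete case of Theorem \ref{main} therefore reads as follows.

\begin{theorem}[Quotients of subgroups of {$\SL_N(\F_q[t])$}]
Let $S\subseteq\SL_N(\F_q[t])$ be finite and symmetric, and suppose that $\Gamma=\langle S\rangle$ is Zariski-dense in $\SL_N$. As $f$ runs over all square-free polynomials, the Cayley graphs of $\Gamma$ modulo $f$ form a family of expanders, and have diameter $O_S(\deg f)$.
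\end{theorem}

Breuillard has conjectured that all connected Cayley graphs of finite simple groups of Lie type of bounded rank are uniformly expanding; see \cite{bb}. We do not prove this. In bounded degree, however, it reduces to a statement about small sets.

\begin{theorem}[Small sets suffice]
Let $G$ be a finite simple group of Lie type of rank at most $r$, and let $S\ni1$ be a symmetric generating set of size at most $d$. Let $\alpha>0$, and suppose that $|SX|\geq(1+\alpha)|X|$ whenever $X\subseteq G$ and $|X|\leq|G|^\alpha$. Then $(G,S)$ is an $\eps$-expander, where $\eps=\eps(r,d,\alpha)>0$.
\end{theorem}

Indeed, for large $G$, Lemma \ref{iso}(ii) with $\Omega=G$ shows that $S$ is $\tau$-diffuse for some $\tau=\tau(d,\alpha)>0$, and Theorem \ref{criterion} applies.

Two questions in positive characteristic are not addressed here. One concerns moduli which are not square-free. The other concerns groups whose Zariski closure is perfect but has a nontrivial unipotent radical.

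\end{document}
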